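\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\del}{\partial}
\newcommand{\delbar}{\overline{\partial}}
\newcommand{\zbar}{\overline{z}}
\newcommand{\pf}{\noindent{\bf Proof}\hspace{.1in}}
\newcommand{\qed}{\hfill\mbox{\rule{1.2mm}{3mm}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Image}{Im}
\DeclareMathOperator{\rank}{rank}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Semisimplicity of monodromy without compactification\\
and a Lefschetz theorem for transcendental maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a complex manifold on which every plurisubharmonic function
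bounded from above is constant. We prove the theorem of the fixed part
for all polarized variations of Hodge structure on $X$, and the
semisimplicity of monodromy for the integral ones. No compactification
and no growth condition is assumed. Among Riemann surfaces, the theorem
of the fixed part characterizes the parabolic ones.

It follows that an integral variation of Hodge structure on an algebraic
variety keeps its connected algebraic monodromy group after pull back by
any holomorphic map from $X$ with Zariski dense image. As an application,
we obtain the open image theorem for the cohomology of smooth projective
varieties over the field of meromorphic functions on $X$, for example on
$\CC^n$.
\end{abstract}

\section{Introduction}

\subsection{Main result}

\subsubsection{Main theorem}

Mochizuki \cite{M} characterized the semisimple local systems on a smooth
quasi projective variety by the existence of a tame pure imaginary
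pluri-harmonic metric. He deduced that semisimplicity is preserved by pull
back along morphisms of such varieties, which answered a question of
Kashiwara. His proof rests on the behaviour of a metric near a divisor at
infinity. We study the same question when the source has no such divisor
and the map is only holomorphic.

We call a connected complex manifold $X$ {\em Liouville} if every
plurisubharmonic function on $X$ which is bounded from above is constant.
We call a connected K\"ahler manifold, not necessarily complete,
{\em parabolic} if it has compactly supported Lipschitz functions
$0\leq\chi_j\leq1$ such that $\int|d\chi_j|^2\to0$, and such that
$\chi_j=1$ on any given compact set for large $j$. The complement of an
arbitrary closed analytic hypersurface in $\CC^n$, with the Fubini-Study
metric, has both properties. Its fundamental group need not be finitely
generated.

\begin{thm}\label{thm;A}
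Let $V=\bigoplus V^p$ be a polarized complex variation of Hodge structure
on a connected complex manifold $X$.
\begin{enumerate}
\item If $X$ is Liouville, the Hodge components of any global flat section
of $V$ are flat.
\item If $X$ is Liouville and the local system of $V$ is defined over
$\ZZ$, then the local system is semisimple.
\item If $X$ has a parabolic K\"ahler metric, then the local system of $V$
is semisimple.
\end{enumerate}
\end{thm}

For a local system $L$, let $G(L)$ be the identity component of the
Zariski closure of its monodromy group. We say that $L$ is
{\em of integral Hodge type} if it is a direct summand of
$L_{\ZZ}\otimes\CC$ for a polarizable variation of $\ZZ$-Hodge structure
$L_{\ZZ}$. The direct summands of $R^ig_{\ast}\CC$, for a smooth projective
morphism $g$, are examples.

\begin{thm}\label{thm;B}
Let $Y$ be a smooth connected quasi projective variety, and let $L$ be a
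semisimple local system on $Y$. Assume that $L$ is of integral Hodge type,
or that $\rank L\leq2$, or that $\dim Y\leq1$. Let $f:X\to Y$ be a
holomorphic map from a Liouville manifold.
\begin{enumerate}
\item The pull back $f^{-1}L$ is semisimple.
\item If $f(X)$ is Zariski dense, then $G(f^{-1}L)$ contains the derived
group of $G(L)$. If moreover $L$ is of integral Hodge type, then
$G(f^{-1}L)=G(L)$.
\end{enumerate}
\end{thm}

For example, let $f$ be a Zariski dense entire curve in a compactification
of $Y$, and put $X=f^{-1}(Y)\subset\CC$. For a local system of integral
Hodge type, $X$ has the same connected algebraic monodromy group as a
general complete intersection curve.

In dimension one, the hypothesis of Theorem \ref{thm;A} is also necessary.
We count compact Riemann surfaces as parabolic.

\begin{thm}\label{thm;C}
The following conditions on a Riemann surface $X$ are equivalent.
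\begin{itemize}
\item[(a)] $X$ is parabolic.
\item[(b)] For every polarized complex variation of Hodge structure on $X$,
the Hodge components of the global flat sections are flat.
\end{itemize}
If $X$ is not simply connected, they are also equivalent to the following.
\begin{itemize}
\item[(c)] Every polarized complex variation of Hodge structure on $X$ has
semisimple monodromy.
\end{itemize}
\end{thm}

\subsubsection{Some remarks}

The theorem of the fixed part is due to Griffiths \cite{Gr} for a compact
base, to Deligne \cite{D1} for algebraic families, and to Schmid \cite{Sch}
for a Zariski open subset of a compact analytic space. See \cite{D1},
\cite{Sch} and \cite{D2} for semisimplicity. Schmid's argument uses the
Liouville property in its last step. Before that, it uses the
compactification and the norm estimates to show that the Hodge norm $|v|$
of a flat section is bounded.

We avoid the boundedness altogether. If the Hodge decomposition has at most
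$w+1$ consecutive pieces, we show that
\[
 -|v|^{-2/(w(w+2))}
\]
is plurisubharmonic. This function is negative, however fast $|v|$ grows.
The proof is local and elementary.

The formulas for the derivatives of $|v|^2$ and the plurisubharmonicity of
$\log|v|$ are well known; see Sabbah and Schnell \cite{SS}, who bound the
gradient of $\log|v|$ by the Poincar\'e metric. We bound it by the Levi form
of $\log|v|$ itself. In weight one, an inequality of this type is visible
from the Siegel upper half space. Functions whose gradient is bounded by
their Levi form go back to Donnelly and Fefferman \cite{DF}, and Kim, Wan
and Zhang \cite{KWZ} proved a similar property of the energy on
Teichm\"uller space. The use of the determinant of a flat subbundle follows
\cite{D1}, and the integration with cut-off functions is standard.

The known results on transcendental maps, such as \cite{Na}, \cite{Br} and
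\cite{CDY}, concern entire curves in $Y$ or in compactified coverings of
high level, and extension across punctures. In Theorem \ref{thm;B} the
source may have infinite genus and there is no condition on the
ramification over the boundary. The conclusion determines the monodromy
group.

The following consequence is proved in the last section.

\begin{thm}[Theorem \ref{thm;open}]
Let $K$ be the field of meromorphic functions on a Liouville manifold, and
let $Z$ be a smooth projective variety defined over a subfield
$K_0\subset K$ finitely generated over $\CC$. The adelic Galois image of $K$
on the cohomology of $Z$ is open in that of $K_0$. In particular, the
$\ell$-adic cohomology is a semisimple Galois module over $K$, and an abelian
variety over $K$ without constant part has finitely many $K$-rational
torsion points.
\end{thm}

This is not formal, because $K$ may contain infinite algebraic extensions of
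$K_0$, such as $\bigcup_n\CC(e^{z/n})$ over $\CC(e^z)$.

We do not settle the transcendental form of Kashiwara's question in full.
We expect Theorem \ref{thm;B} to hold for every semisimple $L$, but our
inequality is false for general harmonic bundles (Remark \ref{rem;harmonic}).

\subsection{The outline of the paper}

\subsubsection{Sections \ref{sec;prelim}--\ref{sec;norm}}

Section \ref{sec;prelim} contains the conventions and the results which we
quote. In Section \ref{sec;norm} we prove the inequality for the Hodge norm.
The main point is Lemma \ref{lem;linear}.

\subsubsection{Sections \ref{sec;fixed}--\ref{sec;pullback}}

Theorem \ref{thm;A} is proved in Section \ref{sec;fixed}. In Section
\ref{sec;pullback} we combine it with the algebraicity of Hodge loci to
obtain Theorem \ref{thm;B}. The case of curves needs a separate argument.

\subsubsection{Sections \ref{sec;converse}--\ref{sec;application}}

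In Section \ref{sec;converse} we construct variations of Hodge structure
from Green functions, and prove Theorem \ref{thm;C}. Section
\ref{sec;application} treats the fields of meromorphic functions.

\section{Preliminary}\label{sec;prelim}

\subsection{Liouville manifolds}

\begin{lem}\label{lem;permanence}
Let $X$ be Liouville.
\begin{enumerate}
\item If $S\subsetneq X$ is a closed analytic subset, then $X-S$ is
Liouville, and $\pi_1(X-S)\to\pi_1(X)$ is surjective.
\item Any connected finite unramified covering $X'$ of $X$ is Liouville.
\end{enumerate}
\end{lem}
\pf
A plurisubharmonic function on $X-S$ which is bounded from above extends to
$X$. The surjectivity holds because $S$ has real codimension at least two.

Let $u$ be plurisubharmonic and bounded from above on $X'$. Its maximum
along the fibres is plurisubharmonic on $X$, and hence constant. Thus $u$
attains its supremum, and so it is constant.
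\qed

\vspace{.1in}
Neither operation changes the group $G(L)$ of a local system. Recall that
$L$ is semisimple if and only if $G(L)$ is reductive.

For a Riemann surface, it is classical that the Liouville property,
parabolicity and the absence of a Green function are equivalent \cite{AS}.
A domain in $\PP^1$ has a Green function if and only if its complement is
not polar.

\subsection{Variations of Hodge structure}

A polarized complex variation of Hodge structure is a flat bundle
$(V,\nabla)$ with a flat hermitian form $S$ and an $S$-orthogonal
$C^{\infty}$-decomposition $V=\bigoplus V^p$, such that $(-1)^pS$ is
positive definite on $V^p$ and
\[
 \nabla V^p\subset A^{1,0}(V^{p-1})\oplus A^1(V^p)\oplus A^{0,1}(V^{p+1}).
\]
We write the three components as $\nabla=\theta+D+\theta^{\dagger}$. The
Hodge metric is $h=\bigoplus(-1)^pS_{|V^p}$, which we take to be linear in
the first variable. The connection $D$ is unitary for $h$, and
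$\theta^{\dagger}$ is the adjoint of $\theta$. The part of degree $-1$ of
$\nabla^2=0$ is $D\theta=0$.

For an integer $w\geq1$, we say that $V$ has {\em length at most $w$} if
$V^p=0$ outside $w+1$ consecutive values of $p$. The exterior powers of $V$
are again polarized complex variations of Hodge structure, on which $\theta$
and $\theta^{\dagger}$ act as derivations.

\subsection{Quoted results}

\subsubsection{Hodge theory}

Let $Y$ be a smooth connected quasi projective variety.

\begin{prop}[Mochizuki \cite{M}]\label{prop;M}
The pull back of a semisimple local system on $Y$ by a morphism from a
smooth quasi projective variety is semisimple.
\end{prop}

\begin{prop}[Cattani-Deligne-Kaplan \cite{CDK}, Corollary 1.3]
\label{prop;CDK}
Let $T_{\ZZ}$ be a polarized variation of $\ZZ$-Hodge structure of weight
$0$ on $Y$, and let $u$ be a multivalued flat section of $T_{\ZZ}$. The set
of points at which some determination of $u$ has type $(0,0)$ is Zariski
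closed in $Y$.
\end{prop}

\begin{prop}[Deligne \cite{D1}, Schmid \cite{Sch}; see also \cite{An}]
\label{prop;ss}
If $L_{\ZZ}$ is a polarizable variation of $\ZZ$-Hodge structure on $Y$,
the $\QQ$-group $G(L_{\QQ})$ is semisimple.
\end{prop}

\begin{prop}[Corlette-Simpson \cite{CS}, Loray-Pereira-Touzet \cite{LPT}]
\label{prop;CS}
Let $\rho:\pi_1(Y)\to SL_2(\CC)$ have Zariski dense image. Then either
$\rho$ projectively factors through a morphism to an orbicurve, or it is the
pull back of a tautological representation of a polydisk Shimura modular
stack.
\end{prop}

In the second case, the adjoint local system is of integral Hodge type on a
finite \'etale covering of $Y$.

\subsubsection{Linear groups}

\begin{prop}[Furstenberg \cite{Fu}]\label{prop;Fu}
Let $k$ be a local field. A subgroup of $PGL_n(k)$ which preserves a
probability measure on $\PP^{n-1}(k)$ is relatively compact, or has a
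subgroup of finite index which preserves a proper non-zero subspace of $k^n$.
\end{prop}

\begin{prop}[Nori \cite{No}, Weisfeiler \cite{We}]\label{prop;SA}
Let $\widetilde{G}\subset GL_m$ be a connected, simply connected, semisimple
$\QQ$-group. The closure of a Zariski dense subgroup of
$\widetilde{G}(\ZZ)$ is open in $\widetilde{G}(\widehat{\ZZ})$.
\end{prop}

\section{The Hodge norm of a flat section}\label{sec;norm}

\subsection{Elementary linear algebra}

The Cauchy-Schwarz inequality gives
$2|h(Av,v)|^2\leq|v|^2(|Av|^2+|A^{\dagger}v|^2)$ for any endomorphism $A$.
If $A$ lowers a grading, the constant improves by an amount which depends
only on the length of the grading.

\begin{lem}\label{lem;linear}
Let $(V,h)$ be a hermitian vector space with an orthogonal decomposition
$V=\bigoplus_{p=0}^wV^p$, and let $A$ be an endomorphism such that
$AV^p\subset V^{p-1}$. For any $v\in V$, we have
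\[
 2\,|h(Av,v)|^2\leq
 \Bigl(1-\frac{1}{(w+1)^2}\Bigr)\,|v|^2\,
 \bigl(|Av|^2+|A^{\dagger}v|^2\bigr).
\]
\end{lem}
\pf
We may assume $|v|=1$. Write $v=\sum v_p$, with $v_{-1}=v_{w+1}=0$, and put
$x_p=|v_p|^2$. For $0\leq p\leq w+1$, put
\[
 c_p=h(Av_p,v_{p-1}),\qquad
 e_p=|Av_p|^2+|A^{\dagger}v_{p-1}|^2,\qquad
 m_p=\frac{x_px_{p-1}}{x_p+x_{p-1}}.
\]
A fraction with denominator $x_p+x_{p-1}=0$ is understood to be $0$. By
orthogonality, $\sum c_p=h(Av,v)$ and $\sum e_p=|Av|^2+|A^{\dagger}v|^2$.

We have $|c_p|^2\leq|Av_p|^2x_{p-1}$ and
$|c_p|^2\leq|A^{\dagger}v_{p-1}|^2x_p$. Multiplying them by $x_p$ and
$x_{p-1}$ respectively and adding, we get $|c_p|^2\leq m_pe_p$. Hence
\begin{equation}\label{eq;cs}
 |h(Av,v)|^2\leq\Bigl(\sum m_p\Bigr)\Bigl(\sum e_p\Bigr).
\end{equation}
Since $\sum_{p=0}^{w+1}(x_p+x_{p-1})=2$, the Cauchy-Schwarz inequality gives
\[
 4\sum m_p
 =2-\sum\frac{(x_p-x_{p-1})^2}{x_p+x_{p-1}}
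 \leq2-\frac12\Bigl(\sum|x_p-x_{p-1}|\Bigr)^2.
\]
The sequence $x_{-1},\ldots,x_{w+1}$ begins and ends with $0$, and its
maximum is at least $1/(w+1)$. Thus $\sum|x_p-x_{p-1}|\geq2/(w+1)$, and
$2\sum m_p\leq1-(w+1)^{-2}$. The claim follows from (\ref{eq;cs}).
\qed

\subsection{The differential inequality}

Let $V$ be a polarized complex variation of Hodge structure of length at
most $w$, and put $\epsilon=1/(w(w+2))$.

\begin{prop}\label{prop;key}
Let $v\neq0$ be a local flat section of $V$, and put $\varphi=\log|v|^2$.
\begin{enumerate}
\item We have
$\sqrt{-1}\,\del\delbar\varphi\geq
 \epsilon\sqrt{-1}\,\del\varphi\wedge\delbar\varphi$.
In other words, $-|v|^{-2\epsilon}$ is plurisubharmonic.
\item If $d\varphi=0$, then $\theta v=\theta^{\dagger}v=0$.
\end{enumerate}
\end{prop}
\pf
It is enough to work on a holomorphic disc with coordinate $z$. Write
$\theta=A\,dz$. Then $D_{\zbar}A=0$, and the flatness of $v$ means
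$D_zv=-Av$ and $D_{\zbar}v=-A^{\dagger}v$. For $N=|v|^2$, we obtain
\[
 N_z=h(D_zv,v)+h(v,D_{\zbar}v)=-2h(Av,v),
\]
\[
 N_{z\zbar}=-2h(AD_{\zbar}v,v)-2h(Av,D_zv)=2|A^{\dagger}v|^2+2|Av|^2.
\]
The last formula proves the second claim. By Lemma \ref{lem;linear},
\[
 |N_z|^2\leq\Bigl(1-\frac{1}{(w+1)^2}\Bigr)N\,N_{z\zbar}
 =\frac{N\,N_{z\zbar}}{1+\epsilon}.
\]
Hence
$\varphi_{z\zbar}=N_{z\zbar}/N-|\varphi_z|^2\geq\epsilon|\varphi_z|^2$.
Finally,
$(-e^{-\epsilon\varphi})_{z\zbar}
 =\epsilon e^{-\epsilon\varphi}(\varphi_{z\zbar}-\epsilon|\varphi_z|^2)$.
\qed

\begin{rem}\label{rem;harmonic}
The grading is needed. The trivial flat line bundle on $\CC$ has the
harmonic metric $|v|^2=e^{z+\zbar}$, for which $\varphi_{z\zbar}=0$ and
$\varphi_z=1$.
\end{rem}

\section{The fixed part and semisimplicity}\label{sec;fixed}

\subsection{The fixed part}

Let $X$ be Liouville, and let $v=\sum v_p$ be a non-zero global flat section
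of $V$. By Proposition \ref{prop;key}, $-|v|^{-2\epsilon}$ is a negative
plurisubharmonic function on $X$. It is therefore constant, and
$\theta v=\theta^{\dagger}v=0$. Then $Dv=0$ as well. The operators $\theta$,
$D$ and $\theta^{\dagger}$ are homogeneous for the Hodge decomposition, so
they annihilate each $v_p$. This proves the first claim of Theorem
\ref{thm;A}.

\subsection{Flat subbundles}

Let $W\subset V$ be a flat subbundle of rank $k>0$. Take a local flat
generator $v$ of $\det W\subset\bigwedge^kV$. It is unique up to a constant,
so $\alpha_W=d\log|v|^2$ is a global real one form on $X$. We will apply
Proposition \ref{prop;key} to $\bigwedge^kV$, and $\epsilon$ denotes the
constant for this variation.

\begin{lem}\label{lem;split}
If $\alpha_W=0$, then the $h$-orthogonal complement of $W$ is flat.
\end{lem}
\pf
We have $\theta v=\theta^{\dagger}v=0$. For a section $s$ of $W$, we get
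$0=\theta(v\wedge s)=v\wedge\theta s$. Thus $\theta$ preserves $W$. In the
same way $\theta^{\dagger}$ preserves $W$, and hence so does
$D=\nabla-\theta-\theta^{\dagger}$. Since $D$ is unitary and
$\theta,\theta^{\dagger}$ are mutually adjoint, all three preserve
$W^{\perp}$.
\qed

\subsection{The end of the proof of Theorem \ref{thm;A}}

\subsubsection{The integral case}

Let $X$ be Liouville, and let the local system be $L_{\ZZ}\otimes\CC$. Let
$W_{\QQ}\subset L_{\QQ}$ be a non-zero local subsystem. The monodromy
preserves the lattice $W_{\QQ}\cap L_{\ZZ}$, so it acts on $\det W$ by
$\pm1$. Hence $-|v|^{-2\epsilon}$ is a single valued negative
plurisubharmonic function, and $\alpha_W=0$.

By Lemma \ref{lem;split}, there is a flat projection onto $W$ over $\CC$.
The existence of such a projection is the solvability of a system of linear
equations over $\QQ$, so there is one over $\QQ$. Thus $L_{\QQ}$ is
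semisimple, and so is $L_{\QQ}\otimes\CC$.

\subsubsection{The parabolic case}

Let $X$ be a parabolic K\"ahler manifold, and let $W\neq0$ be any flat
subbundle. Taking the trace of the inequality in Proposition \ref{prop;key}
with respect to the K\"ahler metric, we obtain
$-d^{\ast}\alpha_W\geq\epsilon|\alpha_W|^2$. We multiply by $\chi_j^2$ and
integrate by parts:
\[
 \epsilon\int\chi_j^2|\alpha_W|^2
 \leq-2\int\chi_j\langle d\chi_j,\alpha_W\rangle
 \leq2\Bigl(\int\chi_j^2|\alpha_W|^2\Bigr)^{1/2}
      \Bigl(\int|d\chi_j|^2\Bigr)^{1/2}.
\]
Hence $\int\chi_j^2|\alpha_W|^2\leq4\epsilon^{-2}\int|d\chi_j|^2\to0$. Thus
$\alpha_W=0$, and $W$ has a flat complement. This completes the proof of
Theorem \ref{thm;A}.
\qed

\begin{rem}
The integrality in the second claim cannot be dropped. An Inoue surface
$S_M$ \cite{In} is a compact quotient of $\mathbb{H}\times\CC$ by a group
which acts on the upper half plane $\mathbb{H}$ by real affine maps,
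including non-trivial translations. The projection to $\mathbb{H}$ is the
period map of a variation of rank two which is not semisimple.
\end{rem}

\section{Pull back by holomorphic maps}\label{sec;pullback}

\subsection{Some reductions}

\begin{lem}
In Theorem {\rm\ref{thm;B}}, the second claim implies the first.
\end{lem}
\pf
The Zariski closure of $f(X)$ is irreducible, because $X$ is a connected
manifold. Let $Y'$ be its smooth locus. By Lemma \ref{lem;permanence}, we
may replace $X$ with $f^{-1}(Y')$. The restriction $L'$ of $L$ to $Y'$ is
semisimple by Proposition \ref{prop;M}, and $(Y',L')$ satisfies the
assumption of the theorem. By the second claim, $G(f^{-1}L)$ lies between
the reductive group $G(L')$ and its derived group. Hence it is reductive.
\qed

\vspace{.1in}
From now on $f(X)$ is Zariski dense. We may replace $Y$ with a dense Zariski
open subset or a connected finite \'etale covering, and $X$ with a connected
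component of its pull back. The Liouville property, the Zariski density and
the two groups are unchanged. We fix $x_0\in X$ and put $y_0=f(x_0)$.

\subsection{Local systems of integral Hodge type}

The groups of a direct summand are the images of those of the whole local
system. So it is enough to prove the following.

\begin{prop}\label{prop;lefschetz}
Let $L_{\ZZ}$ be a polarizable variation of $\ZZ$-Hodge structure on $Y$.
Then $G(f^{-1}L_{\QQ})=G(L_{\QQ})$.
\end{prop}
\pf
Put $G=G(L_{\QQ})$ and $H=G(f^{-1}L_{\QQ})\subset G$. After passing to a
finite covering of $X$, we may assume that $H$ is the Zariski closure of the
monodromy on $X$. It is reductive by Theorem \ref{thm;A}. A reductive
subgroup of a general linear group is the stabilizer of its invariant
tensors (\cite{D3}, Proposition 3.1). Thus it suffices to show, for
\[
 T_{\ZZ}=L_{\ZZ}^{\otimes a}\otimes(L_{\ZZ}^{\vee})^{\otimes b},
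 \qquad
 I=H^0(X,f^{-1}T_{\ZZ}),
\]
that $G$ fixes $I\subset T_{\ZZ,y_0}$ pointwise.

By the first claim of Theorem \ref{thm;A}, $I$ has a Hodge structure for
which the evaluation $I\to T_{\ZZ,f(x)}$ is a morphism of Hodge structures
at every $x\in X$. It is polarizable. We regard it as a constant variation
on $Y$. Then $\Hom(I,T_{\ZZ})$ is a polarizable variation of weight $0$ on
$Y$. Let $u$ be its multivalued flat section determined by the inclusion at
$y_0$.

At any point $f(x)$, the determination of $u$ along the image of a path from
$x_0$ to $x$ has type $(0,0)$. By Proposition \ref{prop;CDK} and the Zariski
density, some determination of $u$ has type $(0,0)$ at each point of $Y$.
There are countably many determinations. By Baire's theorem and analytic
continuation, one of them has type $(0,0)$ on the whole universal covering
of $Y$. Applying the deck transformations, we see that all of them do.

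The polarization is definite on the classes of type $(0,0)$, and it takes
the same value on all the determinations. Since they lie in a lattice, they
are finite in number. Hence a subgroup of finite index in $\pi_1(Y)$ fixes
$u$, and $G$ fixes $I$ pointwise.
\qed

\subsection{Local systems on curves}

The next proposition is a standard combination of recurrence with
Furstenberg's lemma.

\begin{prop}\label{prop;curve}
Let $B$ be a smooth connected curve, and let $\rho:\pi_1(B)\to G$ have
Zariski dense image in a connected semisimple complex group. If $X$ is
Liouville and $f:X\to B$ is holomorphic and non-constant, then
$\rho(f_{\ast}\pi_1(X))$ is Zariski dense in $G$.
\end{prop}
\pf
Put $\Gamma=\pi_1(B)$ and $\Lambda=f_{\ast}\pi_1(X)$. The map $f$ lifts to
the covering $B_{\Lambda}$ associated with $\Lambda$. The negative of a Green
function of $B_{\Lambda}$ would pull back to a non-constant negative
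plurisubharmonic function on $X$. Hence $B_{\Lambda}$ is parabolic.

Let $\chi_j$ be its cut-off functions. The lifts of a small disc in $B$ are
indexed by $\Gamma/\Lambda$. Let $a_j(c)$ be the mean of $\chi_j$ on the
lift with index $c$. The function $a_j$ has finite support, and
$\|a_j\|_{\ell^2}\geq1$ for large $j$. For each $\gamma\in\Gamma$, the
Poincar\'e inequality on the lifts of a neighbourhood of a loop representing
$\gamma$ gives
\begin{equation}\label{eq;almost}
 \sum_c|a_j(\gamma c)-a_j(c)|^2\leq C_{\gamma}\int|d\chi_j|^2
 \longrightarrow0.
\end{equation}

Suppose that the Zariski closure $H$ of $\rho(\Lambda)$ is not $G$. By
Chevalley's theorem, $H$ is the stabilizer of a line in a representation of
$G$. Projecting to a suitable summand, we find an irreducible representation
$E$ with $\dim E>1$ and an $H$-stable line $l\subset E$. Every subgroup of
finite index in $\Gamma$ acts irreducibly on $E$.

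Some element of $\Gamma$ has an eigenvalue $\lambda$ on $E$ which is not a
root of unity. Indeed, the eigenvalues have bounded degree over a finitely
generated field. If they were all roots of unity, there would be finitely
many traces, and the image of $\Gamma$ in $SL(E)$ would be finite by
Burnside's theorem.

Take a finitely generated field over which the representation, $l$ and
$\lambda$ are defined. By \cite{Ti}, Lemma 4.1, it embeds in a local field
$k$ with $|\lambda|\neq1$. Since the determinants are $1$, the image of
$\Gamma$ in $PGL(E_k)$ is not relatively compact. By (\ref{eq;almost}), any
weak limit of the probability measures
$\|a_j\|^{-2}\sum_c a_j(c)^2\,\delta_{c\cdot l}$ on $\PP(E_k)$ is
$\Gamma$-invariant. This contradicts Proposition \ref{prop;Fu}.
\qed

\subsection{The end of the proof of Theorem \ref{thm;B}}

We may assume that the monodromy of $L$ lies in the connected reductive
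group $G=G(L)$. In the two remaining cases it suffices to show that
$H=G(f^{-1}L)$ surjects onto the adjoint group of $G$. Indeed, $G$ is then
the product of $H$ and its centre, so $H$ contains the derived group.

If $\dim Y\leq1$, the surjectivity follows from Proposition
\ref{prop;curve}.

Let $\rank L\leq2$. There is nothing to prove unless $G\supset SL_2$. On a
finite \'etale covering, the character $\det L$ has torsion free image, and
hence has a square root. After twisting by it, we may assume $G=SL_2$, and
we apply Proposition \ref{prop;CS}. In its first case, after shrinking $Y$,
the projective monodromy is pulled back by a dominant morphism $g:Y\to B$ to
a smooth curve. The map $g\circ f$ is not constant, and we use Proposition
\ref{prop;curve}. In its second case, we apply Proposition
\ref{prop;lefschetz} to the adjoint local system.
\qed

\section{The converse for Riemann surfaces}\label{sec;converse}

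In Theorem \ref{thm;C}, the condition (a) implies (b) and (c) by Theorem
\ref{thm;A}. Let $X$ be a Riemann surface with a Green function $g(x,y)>0$,
and let $\widetilde{X}$ be its universal covering. We show that (b) fails,
and that (c) fails if $X$ is not simply connected.

We use the following construction. Let $S$ be a hermitian form of signature
$(n,1)$, and let $\rho:\pi_1(X)\to U(S)$ be a representation. A
$\rho$-equivariant holomorphic map from $\widetilde{X}$ to the space of
negative lines defines a polarized complex variation of Hodge structure:
$V^1$ is the line, and $V^0$ is its $S$-orthogonal complement.

\subsection{The failure of the fixed part}

Fix $y\in X$, and normalize $g(\cdot,y)$ to have the singularity $-\log|z|$
at $y$. There is a holomorphic function $\zeta$ on $\widetilde{X}$ with
$|\zeta|=e^{-g(\cdot,y)}<1$. The deck transformations multiply $\zeta$ by a
unitary character $\kappa$. Take $\rho=1\oplus\kappa$, the form
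$-|u_0|^2+|u_1|^2$, and the line spanned by $(1,\zeta)$.

The vector $(1,0)$ is a global flat section. Its component in $V^0$ vanishes
exactly at $y$, so that component is not flat.

\subsection{The failure of semisimplicity}

\subsubsection{The Heisenberg group}

Consider on $\CC^3$ the hermitian form
$|u_1|^2-\Image(u_0\overline{u}_2)$. The vector $(\tau,\zeta,1)$ is negative
if and only if $\Image\tau>|\zeta|^2$. The transformations
\begin{equation}\label{eq;heisenberg}
 (\tau,\zeta)\longmapsto
 \bigl(\tau+2\sqrt{-1}\,\overline{a}\zeta+\sqrt{-1}\,|a|^2+b,\;\zeta+a\bigr),
 \qquad a\in\CC,\ b\in\RR,
\end{equation}
form a unipotent subgroup of the unitary group, which acts freely.

\begin{lem}\label{lem;heisenberg}
Let $\tau$ and $\zeta$ be holomorphic functions on $\widetilde{X}$. Assume
that $d\zeta$ and $u=\Image\tau-|\zeta|^2$ descend to $X$, that $u>0$, and
that the pair $(\tau,\zeta)$ does not descend to $X$. Then {\rm(c)} fails.
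\end{lem}
\pf
For a deck transformation $\gamma$, we have $\zeta\circ\gamma=\zeta+a$ for a
constant $a$. The invariance of $u$ shows that the holomorphic function
$\tau\circ\gamma-\tau-2\sqrt{-1}\,\overline{a}\zeta-\sqrt{-1}\,|a|^2$ is
real, and hence constant. Thus $(\tau,\zeta)$ is equivariant for a
homomorphism to the group (\ref{eq;heisenberg}). The resulting monodromy is
unipotent and non-trivial, so it is not semisimple.
\qed

\subsubsection{The non-planar case}

Assume that $X$ contains a non-separating simple closed curve. Then there
are compactly supported closed real one forms $\alpha$ and $\eta$ with
$\int\alpha\wedge\eta\neq0$. Let $\alpha_0$ be the component of $\alpha$
orthogonal to the $L^2$-closure of $dC_c^{\infty}(X)$. It is closed and
coclosed, and hence smooth. It is not exact, because
$\int\alpha_0\wedge\eta=\int\alpha\wedge\eta$. Therefore its $(1,0)$-part
$\omega$ is a square integrable holomorphic form with a non-zero period.

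The function $g(x,\cdot)$ is locally integrable, and it is bounded outside
any neighbourhood of $x$. Hence the Green potential of the finite measure
$\sqrt{-1}\,\omega\wedge\overline{\omega}$ is finite. A constant multiple of
it is a smooth function $u>0$ with
$\del\delbar u=-\omega\wedge\overline{\omega}$.

Let $\zeta$ be a primitive of $\omega$ on $\widetilde{X}$. Then
$u+|\zeta|^2$ is harmonic, so it is the imaginary part of a holomorphic
function $\tau$. Lemma \ref{lem;heisenberg} applies.

\subsubsection{The planar case}

Otherwise $X$ is a domain in $\PP^1$, by Koebe's theorem. Its complement is
not polar, and it is disconnected because $X$ is not simply connected. Write
it as a disjoint union of non-empty compact sets $E_1$ and $E_2$, with $E_1$
not polar.

The set $\PP^1-E_1$ is connected: a component which does not meet $X$ would
lie in $E_2$, and would be open and closed in $\PP^1$. Let $u$ be the Green
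function of $\PP^1-E_1$ with pole at a point of $E_2$. It is positive and
harmonic on $X$. Its conjugate has a non-zero period on the boundary of a
small smoothly bounded neighbourhood of $E_2$. We apply Lemma
\ref{lem;heisenberg} with $\zeta=0$ and $\Image\tau=u$. This completes the
proof of Theorem \ref{thm;C}.
\qed

\section{An application}\label{sec;application}

\subsection{Preliminary (adelic closures)}

Let $M$ be a lattice. For a subgroup $\Gamma\subset GL(M)$, let
$\widehat{\Gamma}$ denote its closure in $GL(M\otimes\widehat{\ZZ})$.

\begin{lem}\label{lem;adelic}
Let $\Lambda\subset\Gamma\subset GL(M)$ be subgroups whose Zariski closures
have the same identity component $G$. If $G$ is semisimple, then
$\widehat{\Lambda}$ has finite index in $\widehat{\Gamma}$.
\end{lem}
\pf
Let $p:\widetilde{G}\to G$ be the simply connected covering. Define
$\widetilde{G}(\ZZ)$ by a faithful representation with a lattice of the form
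$M\oplus M'$. The group $\Delta=p(\widetilde{G}(\ZZ))$ has finite index in
$G(\QQ)\cap GL(M)$ (\cite{Bo}, Th\'eor\`eme 8.9). Hence $\Gamma\cap\Delta$ and
$\Lambda\cap\Delta$ have finite index in $\Gamma$ and $\Lambda$
respectively, and we may assume $\Gamma\subset\Delta$.

The inverse image of $\Lambda$ in $\widetilde{G}(\ZZ)$ is Zariski dense. By
Proposition \ref{prop;SA}, its closure has finite index in
$\widetilde{G}(\widehat{\ZZ})$. Applying $p$, we see that
$\widehat{\Lambda}$ has finite index in
$p(\widetilde{G}(\widehat{\ZZ}))$, which contains $\widehat{\Gamma}$.
\qed

\subsection{The open image theorem over fields of meromorphic functions}

Let $K$ be the field of meromorphic functions on a Liouville manifold $X$.
Any variety over $K$ is defined over a subfield which is finitely generated
over $\CC$.

\begin{thm}\label{thm;open}
Let $K_0\subset K$ be finitely generated over $\CC$, and let $Z$ be a smooth
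projective variety over $K_0$.
\begin{enumerate}
\item In the automorphism group of
$H^i(Z_{\overline{K}},\widehat{\ZZ})/\mathrm{torsion}$, the image of
$\Gal(\overline{K}/K)$ is open in the image of
$\Gal(\overline{K}_0/K_0)$.
\item The representations $H^i(Z_{\overline{K}},\QQ_{\ell})$ of
$\Gal(\overline{K}/K)$ are semisimple.
\item Let $A$ be an abelian variety over $K$ which contains no non-zero
abelian subvariety obtained by base change from $\CC$. Then the torsion
subgroup of $A(K)$ is finite.
\end{enumerate}
\end{thm}
\pf
Extend $Z$ to a smooth projective family over a smooth affine variety $Y$
with function field $K_0$. Let $L_{\ZZ}$ be its $i$-th cohomology modulo
torsion, and let $\Gamma$ be the monodromy group. Let $K_{\infty}/K_0$ be
the Galois extension cut out by the representation in the first claim. By
the comparison theorem, $\Gal(K_{\infty}/K_0)=\widehat{\Gamma}$. We have to
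show that $K\cap K_{\infty}$ is finite over $K_0$.

Remove from $X$ the polar sets of finitely many generators of $\CC[Y]$. We
obtain a Liouville manifold $X^{\circ}$ and a holomorphic map
$f:X^{\circ}\to Y$. Its image is Zariski dense, because $\CC[Y]\to K$ is
injective. Let $\Lambda\subset\Gamma$ be the monodromy group on $X^{\circ}$.
By Propositions \ref{prop;ss} and \ref{prop;lefschetz} and Lemma
\ref{lem;adelic}, the index $d=[\widehat{\Gamma}:\widehat{\Lambda}]$ is
finite.

Let $K_1\subset K\cap K_{\infty}$ be a finite extension of $K_0$. It is the
function field of a connected finite \'etale covering $Y_1\to Y$, on whose
fibre $\widehat{\Gamma}$ acts transitively. The elements of $\CC[Y_1]$ are
meromorphic on $X^{\circ}$ and integral over $\CC[Y]$, so they are
holomorphic. Thus $f$ lifts to $Y_1$, and $\widehat{\Lambda}$ fixes a point
of the fibre. Hence $[K_1:K_0]\leq d$, which proves the first claim.

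It follows that the Zariski closure of the $\ell$-adic image of
$\Gal(\overline{K}/K)$ has the identity component
$G(L_{\QQ})\otimes\QQ_{\ell}$. This group is semisimple, which gives the
second claim.

For the third claim, take for $Z$ a model of $A$ over some $K_0$, and take
$i=1$. The torsion points of $A(K)$ are defined over $K'=K\cap K_{\infty}$,
which is finitely generated over $\CC$. The $K'/\CC$-trace of $A$ vanishes
by assumption. By the Lang-N\'eron theorem \cite{LN}, the group $A(K')$ is
finitely generated, so its torsion subgroup is finite.
\qed

\end{document}
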